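\documentclass{amsart}
\usepackage{amsfonts}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\db}{\overline{\partial}}
\newcommand{\Nb}{\overline{N}}
\newcommand{\br}[1]{\langle #1\rangle}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\ord}{\operatorname{ord}}

\begin{document}
\title[The error term in Gol'dberg's inequality]{The error term in Gol'dberg's
inequality and in the second main theorem for moving targets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Yamanoi proved Gol'dberg's conjecture in the form
\[
(k-1)\Nb(r,f)\le N(r,1/f^{(k)})+\varepsilon T(r,f),
\]
where $f$ is transcendental and meromorphic in the plane, $k\ge2$, and $r$
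avoids a set of logarithmic density zero. We show that $\varepsilon T(r,f)$ can
be replaced by a fixed power of $\log (rT(r,f))$, outside a set of finite
measure. For $f$ of finite order, it follows that the exponent of convergence of
the distinct poles of $f$ is at most that of the zeros of $f''$.

The same method removes the $\varepsilon$ from the truncated second main theorem
for moving targets $a_1,\dots,a_q$. For every $q$ we obtain the error term
$O\big(\sum_jT(r,a_j)+\log^+T(r,f)+\log r\big)$, which is the one Nevanlinna had
for three targets.
\end{abstract}

\subjclass[2020]{30D35, 30D30, 30G20}
\maketitle

\section{Introduction}\label{s-intro}

Throughout, $T(r,f)$ is the Nevanlinna characteristic of a meromorphic function
$f$ in $\C$. The function $N(r,f)$ counts the poles of $f$ with multiplicity,
and $\Nb(r,f)$ counts each pole once. The classical results of Nevanlinna theory
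that we use can be found in \cite{GO}, \cite{Ha}.

Gol'dberg conjectured that the distinct poles of $f$ are no more frequent than
the zeros of $f''$, up to a small error. Yamanoi \cite{Y2} proved that for
transcendental $f$, $k\ge2$ and $\varepsilon>0$,
\begin{equation}\label{yam}
(k-1)\Nb(r,f)\le N(r,1/f^{(k)})+\varepsilon T(r,f)
\end{equation}
outside a set of logarithmic density zero. This leaves the true size of the
error open. In particular, (\ref{yam}) says nothing when $\Nb(r,f)=o(T(r,f))$,
as happens if the poles are sparse or their multiplicities tend to infinity. Our
main result is that the error is at most polylogarithmic.

\begin{theorem}\label{main}
There is an absolute constant $\kappa$ with the following property. Let $f$ be
transcendental and meromorphic in $\C$, and let $k\ge2$. Then for all
sufficiently large $r$ and all $R\in(r,2r]$,
\begin{equation}\label{e-main}
(k-1)\Nb(r,f)\le N(r,1/f^{(k)})
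+(\log r)\left(\log\frac{R\,T(R,f)}{R-r}\right)^{\kappa}.
\end{equation}
The coefficient $k-1$ cannot be increased. For $k=2$ the error term cannot be
replaced by any function of $r$ alone.
\end{theorem}

\begin{corollary}\label{cor}
For $f$ and $k$ as above,
\[
(k-1)\Nb(r,f)\le N(r,1/f^{(k)})+O\big(\log^{\kappa+1}(rT(r,f))\big)
\]
outside a set of finite Lebesgue measure. If $f$ has finite order, the error is
$O(\log^{\kappa+1}r)$ with no exceptional set, and the exponent of convergence
of the distinct poles of $f$ is at most that of the zeros of $f^{(k)}$.
\end{corollary}

The proof of (\ref{yam}) rests on a second main theorem for moving targets, and
the same question arises for that theorem. Nevanlinna \cite{Ne} proved it for
three targets, by a M\"obius transformation, and asked for the general case.
Osgood \cite{Os} and Steinmetz \cite{St} obtained the general case without
truncation, and Yamanoi \cite{Y1} obtained it with truncation. Another approach
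is due to McQuillan; see \cite{Ga}. All of these results have a term
$\varepsilon T(r,f)$ that is absent for three targets. Our second result removes
this term.

\begin{theorem}\label{smt}
Let $q\ge3$ and let $f,a_1,\dots,a_q$ be distinct meromorphic functions in $\C$.
Then, outside a set of finite Lebesgue measure,
\begin{align*}
(q-2)T(r,f)\le{}&\sum_{j=1}^q\Nb\Big(r,\frac1{f-a_j}\Big)
+C_q\sum_{j=1}^qT(r,a_j)\\
&+O\big(\log^+T(r,f)+\log r\big),
\end{align*}
where $C_q$ depends only on $q$.
\end{theorem}

The targets are not assumed to be small. For rational targets, the error term is
the classical one for constant targets.

\begin{remark}
Before \cite{Y2}, Frank and Weissenborn \cite{FW} had treated functions with
simple poles. Langley \cite{La2} had shown that if $f$ has finite order and
$f^{(k)}$ has finitely many zeros, then $f$ has finitely many poles. Corollary
\ref{cor} needs no hypothesis on the zeros, but it does not recover Langley's
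finiteness statement.
\end{remark}

\begin{remark}
Outside a set of finite logarithmic measure, the error in (\ref{e-main}) is
$O(\log r\,\log^\kappa T(r,f))$. Thus (\ref{e-main}) improves (\ref{yam})
whenever $T(r,f)$ grows faster than $\log r\,(\log\log r)^\kappa$. We have not
optimized $\kappa$, and we do not know whether the error in Corollary \ref{cor}
can be reduced to $O(\log(rT(r,f)))$.
\end{remark}

Our argument has a loose parallel in Zhang's determination \cite{Zh} of the best constant in
the area--length inequality of Ahlfors \cite{Ah}. Zhang shows that branch points
away from the omitted values can only help. He then separates the whole sheets
of the surface, which are counted exactly, from the leftover pieces, which alone
are estimated by length. An analogous separation appears below for moving points.
None of the lemmas of \cite{Zh} is used, and the separation is made analytically
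instead of by cutting. The proof has two parts.

\medskip
\noindent\textbf{(A). Charging the error to the targets.} We construct a
derivative $s$ of $f$ relative to the targets. Its zeros play the role of branch
points. Where $f$ moves much faster than the targets, they contribute with the
favourable sign, however many sheets $f$ sweeps out. A wrong sign can come only
from places where $f$ is about as slow as the targets. To treat both situations
at once, we complete $s$ to a vector $S$ satisfying $|\db S|\le q^cB|S|$, where
$c$ is an absolute constant and $B$ depends only on the targets (Theorem
\ref{vector}). By Lemma \ref{jensen}, the whole error is then bounded by areas
and lengths of the covering surfaces of the functions $(a_i-a_j)/(a_i-a_l)$. No
length of $f$ appears. This proves Theorem \ref{smt}.

\medskip
\noindent\textbf{(B). Using very few targets.} As in \cite{Y2}, the targets for
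Theorem \ref{main} are polynomials that approximate $f$ locally. To approximate
$f$ along a whole circle would require too many of them. We use instead the
Taylor polynomials of $f$ at polylogarithmically many points of an annulus. Each
of them controls $S$ only on a tiny disk, but together these disks absorb almost
all of the harmonic measure (Lemma \ref{ice}). A maximum principle then gives a
local form of the main theorem (Theorem \ref{local}).

\begin{remark}
Several devices below are borrowed. Lemma \ref{jensen} is a vector counterpart
of the similarity principle for generalized analytic functions \cite{Ve}. The
quantity $h_i|g_i|$ in Section \ref{s-vector} is modelled on the estimate of
Beardon and Pommerenke \cite{BP} for the hyperbolic metric. Lemma \ref{ice} is
an elementary case of the ``crushed ice'' effect of Rauch and Taylor \cite{RT}.
The barrier in Section \ref{s-local} is used as in \cite{Ah2}.
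\end{remark}

\section{Some notation}\label{s-not}

We write $\D$ for the unit disk, $\Delta$ for the Laplacian, and $\db$ for
$\partial/\partial\overline z$. Integrals without a stated measure are taken
with respect to area. Vectors in $\C^N$ carry the Hermitian product
$(\cdot,\cdot)$ and the Euclidean norm. The mean of a function $w$ on $|z|=r$ is
denoted by $M_r(w)$.

For $x\in\C\setminus\{0\}$ put
\[
\br{x}=\sqrt{1+\log^2|x|}.
\]
Then $\br{1/x}=\br{x}$, $\br{xy}\le\br{x}+\br{y}$, and $|x|\br{x}$ increases
with $|x|$. If $x$ is a holomorphic function without zeros, then
\begin{equation}\label{dbr}
|\db\br{x}|\le|x'/x|.
\end{equation}
We also have
\begin{equation}\label{mass}
\int_{\C}\frac{1}{|x|^2\br{x}^2}=2\pi^2 .
\end{equation}

\section{An area--length form of Jensen's inequality}\label{s-jensen}

In this section we prove the estimate through which all errors are measured in
Sections \ref{s-smt} and \ref{s-local}.

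\begin{lemma}\label{jensen}
Let $U\subset\C$ be open and let $Z\subset U$ be finite. Let $S:U\setminus
Z\to\C^N$ be bounded and locally Lipschitz, with
\[
|\db S|\le\beta|S|\quad\text{a.e.},\qquad \beta\in L^2(U).
\]
Let $G\ge0$ be a Lipschitz function with compact support in $U$. Assume that
$\Delta G=2\pi(\mu_1-\mu_0)$, where $\mu_0,\mu_1$ are probability measures with
compact support in $U\setminus Z$. Then
\begin{equation}\label{e-jensen}
\int\log|S|\,d\mu_0\le\int\log|S|\,d\mu_1
+\frac1\pi\int\big(\beta|\nabla G|+\beta^2G\big).
\end{equation}
\end{lemma}

\begin{proof}
First assume that $S$ is smooth and has no zeros on a neighborhood of the
supports, and that $\beta=|\db S|/|S|$. Put
\[
w=\log|S|,\qquad P=\frac{(S_z,S)}{|S|^2},\qquad
\alpha=\frac{(S_{\overline z},S)}{|S|^2}.
\]
Then $2w_z=P+\overline\alpha$ and $|\alpha|\le\beta$. Differentiation and the
Cauchy--Schwarz inequality give
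\[
P_{\overline z}-\alpha_z=
\Big(\frac{|S_z|^2}{|S|^2}-|P|^2\Big)
-\Big(\frac{|S_{\overline z}|^2}{|S|^2}-|\alpha|^2\Big)\ge-\beta^2 .
\]
Therefore
\[
\Delta w=2\big(P_{\overline z}+\overline{\alpha_z}\big)
\ge4\operatorname{Re}\alpha_z-2\beta^2 .
\]
Multiplying by $G$ and integrating by parts gives (\ref{e-jensen}).

In the general case, $S$ is bounded, so its distributional derivative $\db S$
has no part supported on $Z$. Hence $\db S\in L^2(U)$. Let $S_\nu$ be
mollifications of $S$, fix $\sigma>0$, and apply the first case to the vectors
$S_\nu\oplus\sigma\in\C^{N+1}$. The $S_\nu$ converge to $S$ almost everywhere,
and uniformly on the supports of $\mu_0$ and $\mu_1$. Moreover,
\[
\frac{|\db S_\nu|}{\sqrt{|S_\nu|^2+\sigma^2}}\longrightarrow
\frac{|\db S|}{\sqrt{|S|^2+\sigma^2}}\le\beta
\quad\text{in }L^2_{\mathrm{loc}}(U).
\]
Thus (\ref{e-jensen}) holds with $\sqrt{|S|^2+\sigma^2}$ in place of $|S|$. Now
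let $\sigma$ decrease to $0$.
\end{proof}

\section{The derivative of a function relative to moving points}\label{s-vector}

In this section we prove Theorem \ref{vector}, which is the first key step.

Let $q\ge2$, let $f,a_1,\dots,a_q$ be distinct meromorphic functions in a plane
domain, and let $\eta>0$. Within this section, $x\lesssim y$ means $x\le q^cy$
for an absolute constant $c$. Put
\[
g_i=f-a_i,\qquad \delta=\min_i|g_i|,\qquad
a_{ij}=a_i-a_j,\qquad \theta_{ij}=a_{ij}'/a_{ij}\quad(i\ne j).
\]
We work outside the discrete set $Z$ of zeros and poles of the $g_i$ and the
$a_{ij}$.

Let $b$ be the vector whose entries are the constant $\eta$ and the functions
\[
\frac{\theta_{ij}-\theta_{il}}{\br{a_{ij}/a_{il}}},\qquad i,j,l\text{ distinct},
\]
and let $B=|b|$. Thus
\begin{equation}\label{B}
B^2=\eta^2+\sum_x\frac{|x'|^2}{|x|^2\br{x}^2},
\end{equation}
where $x$ runs over the functions $a_{ij}/a_{il}$. By (\ref{dbr}),
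\begin{equation}\label{db}
|\db b|\le B^2 .
\end{equation}
Finally put
\begin{equation}\label{H}
H=\Big(\eta+\max_{i\ne l}|\theta_{il}|\Big)\max_i\min_{l\ne i}\br{a_{il}}.
\end{equation}

\begin{theorem}\label{vector}
There is a vector function $S$, locally Lipschitz outside $Z$, with the
following properties.

(i) $|\db S|\lesssim B|S|$ almost everywhere.

(ii) $|S|\ge\eta\delta/q$.

(iii) $|S|\lesssim|g_j'|+|g_j|\br{g_j}H$ for every $j$.
\end{theorem}

We first define a derivative adapted to one target. For $j\ne i$ put
\[
h_{ij}=\br{g_i/a_{ij}},\qquad h_i=\min_{j\ne i}h_{ij},\qquad
p_{ij}=\frac{h_{ij}^{-2}}{\sum_{l\ne i}h_{il}^{-2}},
\]
\[
\Theta_i=\sum_{j\ne i}p_{ij}\theta_{ij},\qquad s_i=g_i'-\Theta_ig_i .
\]

\begin{lemma}\label{one}
Almost everywhere,
\begin{align}
|\Theta_i-\theta_{ij}|&\lesssim Bh_{ij},\label{one1}\\
|g_i|\,|\db h_i|&\lesssim|s_i|+Bh_i|g_i|,\label{one2}\\
|\db s_i|&\lesssim B\big(|s_i|+Bh_i|g_i|\big).\label{one3}
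\end{align}
\end{lemma}

\begin{proof}
Since $p_{il}\le h_i^2/h_{il}^2$, we have
\begin{equation}\label{avg}
\sum_lp_{il}h_{il}\le qh_i .
\end{equation}
By the definition of $B$,
\[
|\theta_{il}-\theta_{ij}|\le B\br{a_{ij}/a_{il}}\le B(h_{ij}+h_{il}).
\]
Averaging over $l$ with the weights $p_{il}$ gives (\ref{one1}).

The logarithmic derivative of $g_i/a_{ij}$ is $s_i/g_i+\Theta_i-\theta_{ij}$.
Hence (\ref{dbr}) and (\ref{one1}) give
\begin{equation}\label{dh}
|\db h_{ij}|\lesssim|s_i/g_i|+Bh_{ij}.
\end{equation}
At almost every point, $\db h_i=\db h_{ij}$ for some $j$ with $h_{ij}=h_i$. This
proves (\ref{one2}).

The $\theta_{ij}$ are holomorphic, and so
\[
\db\Theta_i=-2\sum_jp_{ij}\frac{\db h_{ij}}{h_{ij}}(\theta_{ij}-\Theta_i).
\]
By (\ref{one1}), (\ref{dh}) and (\ref{avg}), we get $|\db\Theta_i|\lesssim
B(|s_i/g_i|+Bh_i)$. Since $\db s_i=-g_i\db\Theta_i$, this proves (\ref{one3}).
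\end{proof}

Next we patch the $s_i$ together, using at each point only targets that are
almost nearest to $f$. We break ties in such a way that two very close targets
are never used together.

\begin{definition}
Put $y_i=i+q\log_2|g_i|$ and $y=\min_iy_i$. The index $i$ is called \emph{active}
at a point if $y_i\le y+\frac12$ there.
\end{definition}

\begin{lemma}\label{two}
If $i$ is active, then $|g_i|\le2\delta$. If $i\ne l$ are both active, then
\begin{equation}\label{e-two}
h_i\lesssim1,\qquad|s_i-s_l|\lesssim B\delta,\qquad
|\nabla(y_i-y_l)|\lesssim|s_i|/\delta+B .
\end{equation}
\end{lemma}

\begin{proof}
Let $|g_m|=\delta$. The inequality $y_i\le y_m+\frac12$ gives
$q\log_2(|g_i|/\delta)\le q$, which is the first assertion.

If $i\ne l$ are active, then $|y_i-y_l|\le\frac12$ while $|i-l|\ge1$. Hence
$\big|\log_2|g_i/g_l|\big|\ge1/(2q)$. Since $a_{il}=g_l-g_i$, it follows that
\[
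\delta/(4q)\le|a_{il}|\le4\delta .
\]
Thus $h_{il}\lesssim1$ and $h_{li}\lesssim1$, and in particular $h_i\lesssim1$.
Now put
\[
W=g_i'-\theta_{il}g_i=g_l'-\theta_{il}g_l .
\]
By (\ref{one1}), both $|s_i-W|$ and $|s_l-W|$ are $\lesssim B\delta$. This gives
the second estimate. The third follows from
\[
|\nabla(y_i-y_l)|\lesssim\Big|\frac{g_i'}{g_i}-\frac{g_l'}{g_l}\Big|
=|W|\,\Big|\frac1{g_i}-\frac1{g_l}\Big|\le\frac{2|W|}{\delta}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{vector}]
Put
\[
\varphi_i=\max\{0,\,1-2(y_i-y)\},\qquad
\chi_i=\frac{\varphi_i}{\sum_l\varphi_l},\qquad s=\sum_i\chi_is_i .
\]
Here $\sum_l\varphi_l\ge1$, and $\chi_i$ vanishes near every point at which $i$
is not active. Define
\[
S=s\oplus(\chi_1h_1g_1b)\oplus\dots\oplus(\chi_qh_qg_qb).
\]
Some $\chi_i$ is at least $1/q$. Hence $|S|\ge B\delta/q$, which gives (ii).

We claim that for every active $i$,
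\begin{equation}\label{size}
|S|\lesssim|s_i|+Bh_i|g_i|\lesssim|S| .
\end{equation}
If $i$ is the only active index, then $\chi_i=1$ and the claim is clear.
Otherwise, by Lemma \ref{two}, we have $h_l\lesssim1$ for all active $l$, and
$|s-s_i|\lesssim B\delta$. The claim then follows from $|S|\ge B\delta/q$.

Now expand $\db S$ by the product rule. The terms in which no $\chi_i$ is
differentiated are $\lesssim B|S|$, by (\ref{db}), (\ref{one2}), (\ref{one3})
and (\ref{size}). The other terms vanish unless at least two indices are active.
At almost every such point, (\ref{e-two}) and (\ref{size}) give
$|\db\chi_i|\lesssim|S|/\delta$. Fix an active index $m$. Since
$\sum_i\db\chi_i=0$, the terms in question are
\[
\sum_i(\db\chi_i)(s_i-s_m)\qquad\text{and}\qquad(\db\chi_i)h_ig_ib ,
\]
where only active $i$ occur. By Lemma \ref{two} they are $\lesssim B|S|$. This
proves (i).

For (iii), let $i$ be active and let $j$ be arbitrary. Put
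$\theta=\eta+\max|\theta_{lm}|$. Then $|\Theta_i|\le\theta$ and
$B\lesssim\theta$, so (\ref{size}) gives
\[
|S|\lesssim|g_i'|+\theta h_i|g_i|\lesssim|g_i'|+|g_i|\br{g_i}H .
\]
We have $|g_i|\le2|g_j|$, and therefore $|g_i|\br{g_i}\lesssim|g_j|\br{g_j}$. If
$j\ne i$, then also
\[
|g_i'|\le|g_j'|+\theta|a_{ij}|\le|g_j'|+3\theta|g_j| .
\]
This proves (iii).
\end{proof}

\begin{corollary}\label{orders}
Let $X$ consist of the poles of the $a_i$ and the zeros of the $a_{ij}$. Let
$p\in Z$ and $m=\max_j\ord_pg_j$. As $z\to p$, we have $S=O(|z-p|^{m-1})$ if
$p\notin X$, and $S=O(|z-p|^{m-2})$ if $p\in X$.
\end{corollary}

\begin{proof}
The function $H$ is bounded near $p$ if $p\notin X$. In any case,
$H=O(\br{z-p}/|z-p|)$. Apply Theorem \ref{vector} (iii) to an index $j$ with
$\ord_pg_j=m$.
\end{proof}

\section{The second main theorem for moving targets}\label{s-smt}

In this section we deduce Theorem \ref{smt} from Lemma \ref{jensen} and Theorem
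\ref{vector}.

\begin{proof}[Proof of Theorem \ref{smt}]
We write $E(r)$ for any quantity that is bounded above by
\[
C_q\sum_jT(r,a_j)+O(\log^+T(r,f)+\log r)
\]
outside a set of finite measure. Replace $f$ by $1/(f-a_q)$, and $a_j$ by
$1/(a_j-a_q)$ for $j<q$. This sends the last target to $\infty$, and it changes
the characteristic of $f$ and the truncated counting functions by at most
$E(r)$. After renaming, it suffices to prove for $q\ge2$ that
\begin{equation}\label{smt1}
(q-1)T(r,f)\le\Nb(r,f)+\sum_{j=1}^q\Nb(r,1/g_j)+E(r),
\end{equation}
in the notation of Section \ref{s-vector}.

Fix a circle $|z|=r_0$ that avoids $Z\cup X$, and let $|z|=r$ be a large circle
that also avoids this set. Take $S$ from Theorem \ref{vector} with $\eta=1/r$,
and put
\[
G(z)=\log^+\frac{r}{\max\{|z|,r_0\}}.
\]

We first show that
\begin{equation}\label{smt2}
\int\big(B|\nabla G|+B^2G\big)\le E(r).
\end{equation}
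Let $A(t)$ be the integral over $|z|<t$ of the sum in (\ref{B}), and let
$I(r)=\int_{r_0}^rA(t)\,dt/t$. For each nonconstant $x=a_{ij}/a_{il}$, integrate
the first main theorem against the finite measure in (\ref{mass}). This gives
$I(r)\le E(r)$. Since $\int\eta^2G=O(1)$, we obtain $\int B^2G\le E(r)$. Outside
a set of finite measure we have $A(r)=rI'(r)\le r(1+I(r))^2$. With
$\sigma=1/(1+A(r))$,
\begin{align*}
\int B|\nabla G|&\le\int_{|z|<r}(G+\sigma)B^2+\int\frac{|\nabla G|^2}{G+\sigma}\\
&\le E(r)+2\pi\log\Big(1+\frac{\log(r/r_0)}{\sigma}\Big)\le E(r).
\end{align*}
This proves (\ref{smt2}).

Let $m$ be the divisor $m(p)=\max_j\ord_pg_j$, and let $N_m(r)$ be its counting
function, with signs. Choose a meromorphic function $\phi$ whose order is $m-2$
on $X$, $m-1$ on $Z\setminus X$, and $0$ elsewhere. By Corollary \ref{orders},
$S/\phi$ is locally bounded, so Lemma \ref{jensen} applies to it. By Theorem
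\ref{vector} (ii), $M_{r_0}(\log|S|)\ge-\log r-O(1)$. Hence Jensen's formula for
$\phi$ and (\ref{smt2}) give
\[
N_m(r)\le M_r(\log|S|)+\Nb(r,f)+\sum_j\Nb(r,1/g_j)+E(r).
\]
By Theorem \ref{vector} (iii),
\[
|S|\le q^c\,\delta\max_j\big(|g_j'/g_j|+\br{g_j}H\big).
\]
The lemma on the logarithmic derivative and the concavity of the logarithm now
show that $M_r(\log|S|)\le M_r(\log\delta)+E(r)$. Thus
\begin{equation}\label{smt3}
N_m(r)-M_r(\log\delta)\le\Nb(r,f)+\sum_j\Nb(r,1/g_j)+E(r).
\end{equation}

Up to a bounded term, the left side of (\ref{smt3}) is the Cartan characteristic
of the curve $[1/g_1:\dots:1/g_q]$. By partial fractions,
\[
\frac{f^\nu}{g_1\cdots g_q}=\sum_j\frac{a_j^\nu}{\prod_{l\ne j}a_{jl}}\cdot\frac1{g_j},
\qquad \nu=0,\ q-1 .
\]
The coefficients here have characteristic at most $E(r)$. Therefore the
characteristic of $[1:f^{q-1}]$, which is $(q-1)T(r,f)+O(1)$, exceeds the left
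side of (\ref{smt3}) by at most $E(r)$. This proves (\ref{smt1}).
\end{proof}

\section{Harmonic measure in a perforated disk}\label{s-ice}

The lemma of this section is needed for Theorem \ref{local}.

Let $n\ge100$ be an integer and let $0<\varepsilon<1/(4n)$. For each point of
the lattice $n^{-1}(\mathbb Z+i\mathbb Z)$ in the annulus $0.55\le|t|\le0.9$,
choose a closed disk with center within $1/(4n)$ of that point and with radius
in $[\varepsilon/2,\varepsilon]$. We call these disks \emph{holes}. They are
disjoint and lie in $1/2<|t|<0.95$. Let $\rho\in[0.95,1]$, and let $\Omega$ be
the disk $|t|<\rho$ with the holes removed.

\begin{lemma}\label{ice}
Let $\omega$ be the harmonic measure of the circle $|t|=\rho$ in $\Omega$. There
is an absolute constant $c>0$ such that
\[
\omega(t)\le\exp\Big(-\frac{cn}{\log(1/\varepsilon)}\Big),\qquad|t|\le\tfrac12 .
\]
\end{lemma}

\begin{proof}
Extend $\omega$ by zero to the holes. It is then subharmonic, so
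$m(x)=\max_{|t|=x}\omega(t)$ is nondecreasing. Let $|t|=x\in[0.6,0.85]$. The
center $\zeta$ of some hole, of radius $\varepsilon'$ say, lies within $1/n$ of
$t$. The maximum principle in the annulus about $\zeta$ with radii
$\varepsilon'$ and $2/n$ gives
\[
\omega(t)\le m(x+3/n)\,\frac{\log(1/(n\varepsilon'))}{\log(2/(n\varepsilon'))}
\le m(x+3/n)\Big(1-\frac{\log2}{\log(1/\varepsilon)}\Big).
\]
Apply this $\lfloor n/12\rfloor$ times, starting from $x=0.6$.
\end{proof}

\section{Poles and zeros in the unit disk}\label{s-local}

In this section we prove the following theorem, which is the second key step.
We denote by
\[
\gamma(z,p)=\log\Big|\frac{1-\overline pz}{z-p}\Big|
\]
the Green function of $\D$.

\begin{theorem}\label{local}
There is an absolute constant $\kappa_1$ with the following property. Let
$k\ge2$, and let $\Lambda$ be sufficiently large in terms of $k$. Let $f$ be
meromorphic near $\overline\D$, with $F=f^{(k)}\not\equiv0$, and let $Y\subset\C$
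be a set of at most $\Lambda$ points. Assume the following.

(a) The zeros and poles of $F$ in $\overline\D$ lie in $Y$ and have total
multiplicity at most $\Lambda$.

(b) $\dist(Y,\partial\D)\ge1/\Lambda$.

(c) For $z\in\overline\D\setminus Y$,
\[
\sum_{j=0}^k\log^+|f^{(j)}(z)|+\log^+\frac1{|F(z)|}+\Big|\frac{F'(z)}{F(z)}\Big|
\le\frac{\Lambda}{\min\{1,\dist(z,Y)\}} .
\]
Put
\[
u(z)=(k-1)\sum_p\gamma(z,p)-\sum_a\gamma(z,a),
\]
where $p$ runs over the distinct poles of $f$ in $\D$, and $a$ runs over the
zeros of $F$ in $\D$, with multiplicity. Then $u(z)\le(\log\Lambda)^{\kappa_1}$
whenever $|z|\le3/4$ and $\dist(z,Y)\ge1/\Lambda$.
\end{theorem}

\begin{proof}
Put $L=\log\Lambda$. In this proof $C$ denotes constants that depend only on
$k$, and $o(1)$ refers to $\Lambda\to\infty$. Let $K=L^{\kappa_0+1}$, where
$\kappa_0$ is the absolute constant that appears in (\ref{final}) below.

Write $u=\log|Q|$, where $Q$ is a quotient of finite Blaschke products. At a
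pole of $f$ of order $m$, the functions $Q$ and $F$ have poles of orders $k-1$
and $m+k$. Hence
\begin{equation}\label{QF}
Q/F\text{ is holomorphic in }\D\text{ and vanishes to order }m+1\text{ at such a pole.}
\end{equation}

\noindent\textbf{Step 1. A maximum point.} Let $d(z)=1-|z|$ and
$\psi=-K\log d\ge0$. Consider the compact set
\[
\mathcal G=\{z:\ d(z)\ge\Lambda^{-3},\ \dist(z,Y)\ge d(z)/\Lambda\}.
\]
It contains all the points in the conclusion. Let $u+\psi$ attain its maximum
$M$ on $\mathcal G$ at $z_0$. It suffices to show that
\begin{equation}\label{M}
M\le1+3KL ,
\end{equation}
for then we may take $\kappa_1=\kappa_0+3$.

If $d(z_0)\le2\Lambda^{-3}$, then by (b), for each pole $p$,
\[
\gamma(z_0,p)\le\frac{(1-|z_0|^2)(1-|p|^2)}{2|z_0-p|^2}
\le\frac{8d(z_0)}{d(p)}\le\frac{16}{\Lambda^2}.
\]
So $u(z_0)\le1$, and (\ref{M}) holds. We therefore assume that
$d(z_0)>2\Lambda^{-3}$ and $M>0$, and derive a contradiction.

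From now on we use the coordinate $t$ given by $z=z_0+d(z_0)t/2$. Distances,
disks and derivatives refer to $t$, except that $F$ keeps its meaning. Thus the
$k$th derivative of $f$ is now $(d(z_0)/2)^kF$, and the factor lies between
$\Lambda^{-C}$ and $1$. For $|t|\le1$ we have $d(z_0)/2\le d\le3d(z_0)/2$. Hence
$|\nabla\psi|\le K$ and $\Delta\psi\ge K/9$ there, so that
\begin{equation}\label{convex}
\psi-K|t|^2/36\ \text{ is subharmonic in }|t|<1 .
\end{equation}

The points of $|t|\le1$ outside $\mathcal G$ are covered by at most $\Lambda$
disks of radius $3/\Lambda$. The points of $|t|\le1$ in $\mathcal G$ have
distance at least $1/\Lambda$ from $Y$. Put $\varepsilon=\Lambda^{-3}$, and let
$\zeta\in\mathcal G$ with $|\zeta|\le0.95$. By (a) and (c), both $|\nabla u|$ and
the logarithmic derivative of $F$ are at most $C\Lambda^2$ on the disk
$|t-\zeta|\le\varepsilon$. On that disk we therefore have
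\begin{equation}\label{const}
F=(1+o(1))F(\zeta),\qquad u+\psi=(u+\psi)(\zeta)+o(1).
\end{equation}

\noindent\textbf{Step 2. The targets.} Let $n=\lceil L^3\rceil$. For each
lattice point of Section \ref{s-ice}, choose a point $\zeta\in\mathcal G$ within
$1/(4n)$ of it. This is possible because the part of $|t|\le1$ outside
$\mathcal G$ has area at most $9\pi/\Lambda$. Let $a_1,\dots,a_q$ be the distinct
polynomials among $0$, $1$ and the Taylor polynomials of $f$ of order $k-1$ at
the points $\zeta$. Then $q\le CL^6$. By (c), the coefficients of the $a_i$ have
modulus at most $\exp(\Lambda^C)$.

Apply Theorem \ref{vector} in $|t|<2$ with $\eta=1$. Let $X$ be the set of zeros
of the $a_{ij}$ in this disk, so that $\#X\le kq^2$. Define
\[
\widetilde S=S\cdot\frac QF\cdot\prod_{x\in X}(t-x)^2 .
\]
By (\ref{QF}) and Corollary \ref{orders}, $\widetilde S$ is locally bounded. It
satisfies $|\db\widetilde S|\le q^cB|\widetilde S|$, with $c$ absolute. Each
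$a_{ij}/a_{il}$ is rational of degree less than $k$, so (\ref{mass}) and
(\ref{B}) give
\begin{equation}\label{B2}
\int_{|t|<2}B^2\le Cq^3 .
\end{equation}

For every $i$, at least one of $|a_i|$ and $|a_i-1|$ is at least $1/2$. By
(\ref{H}) it follows that
\begin{equation}\label{Hb}
H\le\Lambda^C\qquad\text{if }|t|\le1\text{ and }\dist(t,X)\ge\Lambda^{-4}.
\end{equation}

\noindent\textbf{Step 3. Upper bounds.} Around each $\zeta$ take a hole with
radius in $[\varepsilon/2,\varepsilon]$ whose boundary has distance at least
$\Lambda^{-4}$ from $X$. Take $\rho\in[0.95,1)$ such that the circle $|t|=\rho$
has distance at least $\Lambda^{-4}$ from $X\cup Y$. Such radii exist because
$\#X\le CL^{12}$ and $\#Y\le\Lambda$. We also arrange that these circles avoid
the zeros of the $g_j$. Let $\Omega$ be the resulting perforated disk.

Consider the boundary of a hole, and let $a_j$ be the Taylor polynomial at its
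center. By (\ref{const}) and Taylor's formula, $|g_j|+|g_j'|\le C|F|$ there, and
by (c), $\br F\le\Lambda^C$. Hence Theorem \ref{vector} (iii) and (\ref{Hb}) give
$|S|\le\Lambda^C|F|$. The center lies in $\mathcal G$, so (\ref{const}) yields
\begin{equation}\label{up1}
\log|\widetilde S|\le M-\psi+Cq^2L\qquad\text{on the boundaries of the holes.}
\end{equation}

On $|t|=\rho$, each of $|f|$, $|f'|$, $|Q|$ and $|1/F|$ is at most
$\exp(\Lambda^C)$, by (a) and (c). Since $M>0$ and $\psi\le3KL$, Theorem
\ref{vector} (iii) and (\ref{Hb}) give
\begin{equation}\label{up2}
\log|\widetilde S|\le M-\psi+\Lambda^C\qquad\text{on }|t|=\rho .
\end{equation}

\noindent\textbf{Step 4. A lower bound.} Inside $|t|<\varepsilon$ choose
$kq+\#X+1$ disks of radius $2\Lambda^{-4}$, at distance at least $\Lambda^{-4}$
from one another. Take $k+1$ points from different disks. The $k$th divided
difference of $g_j$ at these points is $1/k!$ times an average of $g_j^{(k)}$
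over their convex hull, by the Hermite--Genocchi formula. As $a_j$ has degree
less than $k$, (\ref{const}) shows that its modulus is at least
$\Lambda^{-C}|F(z_0)|$. Consequently, for a suitable constant $C_1=C_1(k)$, the
inequality
\[
|g_j|<\Lambda^{-C_1}|F(z_0)|
\]
cannot hold at all of the $k+1$ points. So for each $j$ it has solutions in at
most $k$ of the disks.

Thus one of the disks contains no point of $X$ and satisfies
$\delta\ge\Lambda^{-C_1}|F(z_0)|$ throughout. Let $\Gamma$ be the concentric
circle of radius $\Lambda^{-4}$. By Theorem \ref{vector} (ii) and (\ref{const}),
\begin{equation}\label{low}
\log|\widetilde S|\ge M-\psi-Cq^2L\qquad\text{on }\Gamma .
\end{equation}

\noindent\textbf{Step 5. The contradiction.} Let $\mu_0$ be normalized length on
$\Gamma$, and let $G$ be its Green potential in $\Omega$, extended by zero. The
boundary of $\Omega$ is smooth, so $G$ is Lipschitz. We have
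$\Delta G=2\pi(\mu_1-\mu_0)$, where $\mu_1$ is the harmonic measure on
$\partial\Omega$, averaged over $\Gamma$. Moreover,
\[
0\le G\le\log(2\Lambda^4),\qquad
\int|\nabla G|^2=2\pi\int G\,d\mu_0\le CL .
\]
By (\ref{B2}) and the Cauchy--Schwarz inequality, the error term of Lemma
\ref{jensen} for $\widetilde S$ is at most $Cq^{2c+3}L$. By Lemma \ref{ice}, the
circle $|t|=\rho$ has $\mu_1$-measure at most $\exp(-L^2/C)$. So the term
$\Lambda^C$ in (\ref{up2}) contributes only $o(1)$.

Insert (\ref{up1}), (\ref{up2}) and (\ref{low}) into (\ref{e-jensen}). The
number $M$ cancels, and we obtain
\begin{equation}\label{final}
\int\psi\,d\mu_1-\int\psi\,d\mu_0\le Cq^{2c+3}L\le CL^{\kappa_0},
\qquad\kappa_0=12c+19 .
\end{equation}
On the other hand, $\mu_1$ is supported in $|t|\ge1/2$ and $\mu_0$ in
$|t|\le\varepsilon$. By (\ref{convex}), the left side of (\ref{final}) is at
least
\[
\frac K{36}\Big(\frac14-\varepsilon^2\Big).
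\]
Since $K=L^{\kappa_0+1}$, this is impossible for large $\Lambda$. Thus (\ref{M})
holds.
\end{proof}

\section{Proof of the main theorem}\label{s-main}

We apply Theorem \ref{local} on dyadic scales and add the results.

\begin{proof}[Proof of Theorem \ref{main}]
Put
\[
F=f^{(k)},\qquad D(s)=(k-1)\Nb(s,f)-N(s,1/F),\qquad
\lambda=\frac{R\,T(R,f)}{R-r}.
\]
Since $f$ is transcendental, $\lambda\ge T(R,f)\ge\log R$ for large $r$.
Constants in this proof may depend on $f$ and $k$. We claim that
\begin{equation}\label{step}
D(s)-D(s/2)\le C(\log\lambda)^{\kappa_1},\qquad 2\le s\le r .
\end{equation}

Divide the interval $[s,sR/r]$ into four equal parts by $s_1<s_2<s_3$. The lemma
on the logarithmic derivative, in its form with two radii, and the first main
theorem give
\[
\sum_{j=0}^kT(s_3,f^{(j)})+T(s_3,1/F)\le C\lambda .
\]
Hence the set $Y_0$ of zeros and poles of $F$ in $|z|<s_2$ has total
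multiplicity at most $\lambda^{C_2}$, for some constant $C_2\ge1$. Apply the
Poisson--Jensen formula in $|z|<s_2$, and also its differentiated form. For
$|z|\le s_1$ we get
\begin{equation}\label{PJ}
\sum_{j=0}^k\log^+|f^{(j)}(z)|+\log^+\frac1{|F(z)|}+s\Big|\frac{F'(z)}{F(z)}\Big|
\le\frac{\lambda^C}{\min\{1,\dist(z,Y_0)/s\}} .
\end{equation}

Put $\tau=\lambda^{-C_2-1}$. There are radii
\[
\rho\in[s,(1+\tau)s],\qquad\rho'\in[s/2,(1+\tau)s/2]
\]
whose circles have distance at least $s\lambda^{-C}$ from $Y_0$. By the bound on
the multiplicities,
\[
|D(\rho)-D(s)|\le1,\qquad|D(\rho')-D(s/2)|\le1 .
\]
We have $\rho\le s_1$ and $0<\log\rho\le\lambda$. So by (\ref{PJ}), the function
$f(\rho z)$ and the set $Y=\rho^{-1}Y_0$ satisfy the hypotheses of Theorem
\ref{local}, with $\Lambda$ a sufficiently large fixed power of $\lambda$. The
conclusion of that theorem holds on the circle $|z|=\rho'/\rho$. The mean of $u$
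on this circle is $D(\rho)-D(\rho')$, and (\ref{step}) follows.

Adding (\ref{step}) over those of the radii $s=r,r/2,r/4,\dots$ that are at
least $2$, we obtain
\[
D(r)\le C(\log r)(\log\lambda)^{\kappa_1}.
\]
As $\lambda\to\infty$ with $r$, this proves (\ref{e-main}) with
$\kappa=\kappa_1+1$.

It remains to give the two examples. For $f=\tan z$, the derivative $f^{(k)}$ is
$1+f^2$ times a polynomial in $f$ of degree $k-1$. The function $f$ omits
$\pm i$ and takes every other value once in each period. Hence
\[
N(r,1/f^{(k)})\le(k-1)\Nb(r,f)+O(\log r),
\]
while $\Nb(r,f)$ grows linearly. So the coefficient $k-1$ cannot be increased.

The second example is of a kind given by Langley \cite{La1}. Let $P\subset\C$ be
any infinite set without finite accumulation points, and let $\Pi$ be an entire
function with simple zeros exactly at $P$. By interpolation, choose an entire
function $h$ whose value and first derivative at each $p\in P$ are such that
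\[
\frac{e^{h(z)}}{\Pi(z)}=-\frac2{z-p}+O(z-p).
\]
Then $g=\exp\int e^h/\Pi$ is meromorphic, has no zeros, and has double poles
with zero residue at the points of $P$. A primitive $f$ of $g$ is therefore
meromorphic with pole set $P$, and $f''=ge^h/\Pi$ has no zeros. Since
$\Nb(r,f)$ can be made to grow arbitrarily fast, no error term depending only on
$r$ is possible.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Take $R=r+1/T(r,f)$ in (\ref{e-main}). By Borel's lemma, $T(R,f)\le2T(r,f)$
outside a set of finite measure, and this gives the first assertion. If $f$ has
finite order, take $R=2r$. The last assertion follows because the exponent of
convergence of a sequence equals the order of its counting function.
\end{proof}

\end{document}
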